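\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{{}^*\!R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\dist}{dist}

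\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Cuspidal Brauer characters]{Cuspidal Brauer characters and modular Harish-Chandra series\\ of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite reductive group with connected centre, and let $\ell$ be a good prime other than the defining characteristic. We determine the span of the cuspidal $\ell$-modular Brauer characters of $G$: it is the solution space of an explicit linear system built from the character tables of relative Weyl groups. We also determine the number of simple modules attached to each Levi subgroup. When the defining characteristic is good, we obtain the partition of the unipotent Brauer characters into Harish-Chandra series, in every type and for arbitrary defect groups. For very good $\ell$, we deduce that a unipotent Brauer character is cuspidal exactly when the corresponding simple module over a rational Cherednik algebra is finite-dimensional.
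\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}

Achar, Henderson, Juteau and Riche~\cite{ahjr} arrange the simple modular perverse sheaves on a nilpotent cone in induction series. They then ask which sheaves are cuspidal, and which series contains a given sheaf. The model for their theory, and its intended application, is the representation theory of finite reductive groups in non-defining characteristic. There the same two questions go back to the construction of modular Harish-Chandra series by Hiss~\cite{hiss} and Geck--Hiss--Malle~\cite{ghm1,ghm2}. In this paper we answer them for the finite groups, under the hypotheses on the primes stated below, by an argument that applies to all types at once.

The answers were known for general linear groups~\cite{dj} and for classical groups at linear primes~\cite{grh}. Dudas--Varagnolo--Vasserot~\cite{dvv1} found them for the unipotent modules of unitary groups by means of categorical actions, proving conjectures of Gerber--Hiss--Jacon~\cite{ghj}. They also determined the `weak' series in types $B$ and $C$~\cite{dvv2}. For exceptional groups, the available information comes mostly from computing decomposition matrices one at a time, and is incomplete; see~\cite{dm}. Eteve~\cite{eteve} has shown that only finitely many unipotent decomposition matrices occur in each type, but these matrices are not known in general. Our method does not require them.

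\subsection{Formulation of the main theorem}

Let $\bG$ be a connected reductive group over $\overline{\F}_p$ with connected centre, let $F$ be the Frobenius map of an $\F_q$-structure, and put $G=\bG^F$. Let $\ell\neq p$ be a good prime for $\bG$, and put $\bk=\overline{\F}_\ell$. We identify $\overline{\Q}_\ell$ with $\C$. If $x$ is a unit of $\overline{\Z}_\ell$ or of $\bk$, then $[x]$ denotes the root of unity of order prime to $\ell$ congruent to $x$; we set $[0]=0$. Write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$. Fix a square root $v$ of $q$ and a negative rational number $c$ such that
\[
\ee(c/2)=[v].
\]
The denominator $d$ of $c$ is the order of $q$ modulo $\ell$.

Let $W$ be the Weyl group of the $BN$-pair of $G$, and $V$ its real reflection representation. A \emph{flat} is an intersection of reflecting hyperplanes. A flat $E$ determines a split Levi subgroup $L_E$ of $G$, whose Weyl group is the pointwise stabilizer $W_E$. We write $L\le M$ if $L$ is conjugate to a split Levi subgroup of $M$, and denote Harish-Chandra induction and restriction by $R_L^G$ and $\sR_L^G$. By~\cite{hiss}, a simple $\bk G$-module $X$ is a quotient of $R_L^GS$ for some cuspidal simple $\bk L$-module $S$, and the pair $(L,S)$ is unique up to conjugacy. We say that $X$ lies in the \emph{series} of $(L,S)$, and call $L$ its \emph{vertex}. One has $\sR_M^GX\neq0$ if and only if $L\le M$.

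A \emph{cuspidal datum} will mean a cuspidal irreducible complex character $\sigma$ of some $L_\sigma=L_{E_\sigma}$. Its stabilizer $W_\sigma$ in $N_W(E_\sigma)/W_{E_\sigma}$ is a reflection group on $E_\sigma$, and $\End(R_{L_\sigma}^G\sigma)$ is the Iwahori--Hecke algebra of $W_\sigma$ with parameters $q^{c_s}$, for certain positive integers $c_s$; see~\cite{hl1} and~\cite[Theorem~8.6]{lusztig}. The choice of $v$ labels the constituents of $R_{L_\sigma}^G\sigma$ as $\rho_{\sigma,\chi}$, with $\chi\in\Irr(W_\sigma)$, compatibly with conjugation and Harish-Chandra restriction~\cite{hl2}. Put
\[
\omega(\chi)=\sum_s c_s\,\chi(s)/\chi(1)\in\Z,
\]
where $s$ runs over the reflections of $W_\sigma$.

Let $\cB=\cB(G)$ be the union of the Lusztig series of semisimple $\ell'$-elements. It is a union of ordinary Harish-Chandra series, and we only consider the cuspidal data of these series. By~\cite{gh}, the modular reductions $\bar\rho$ of the $\rho\in\cB$ form a basis of the Grothendieck group of $\bk G$-modules. So we regard Brauer characters as elements of $\C\cB$. For a simple module $X$, let
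\[
\Phi_X=\sum_{\rho\in\cB}[\bar\rho:X]\,\rho
\]
be the $\cB$-part of the character of its projective cover.

An \emph{arc} for $\sigma$ is a tuple $\gamma=(w;\lambda_1,\dots,\lambda_k;r_1,\dots,r_k)$, where $k\ge0$ and
\[
w\in W_\sigma,\qquad 0\neq\lambda_i\in E_\sigma\otimes\C,\qquad r_i\in\Q,\qquad w\lambda_i=\ee(r_i)\lambda_i .
\]
It is \emph{$\ell$-regular} if the denominators of the $r_i$ are prime to $\ell$. Let $L_\gamma$ be the Levi subgroup of the smallest flat whose complexification contains all the $\lambda_i$. Let $W_i$ be the subgroup of $W_\sigma$ fixing $\lambda_1,\dots,\lambda_i$, and let $\Omega_i=\sum c_s s\in\C W_\sigma$, the sum being over the reflections of $W_i$. The $\Omega_i$ commute with $w$ and with each other, and their eigenvalues are integers. Define
\[
\Omega_\gamma=\sum_{i=1}^k r_i(\Omega_{i-1}-\Omega_i),\qquad
\Theta_\gamma=\sum_{\chi\in\Irr(W_\sigma)}\chi\bigl(w\,\ee(c\,\Omega_\gamma)\bigr)\,\rho_{\sigma,\chi}\in\C\cB .
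\]
This vector depends only on $w$, the subgroups $W_i$, and the $r_i$ modulo $d$. In particular, there are only finitely many such vectors.

\begin{thm}\label{thm:main}
Assume that the centre of $\bG$ is connected and that $\ell\neq p$ is good for $\bG$.
\begin{enumerate}
\item For every split Levi subgroup $L$, the characters $\Phi_X$ with $\sR_L^GX\neq0$ form a basis of the space spanned by the $\Theta_\gamma$, where $\gamma$ runs over the $\ell$-regular arcs, for all cuspidal data, such that $L_\gamma\le L$.
\item An element $\sum f_{\sigma,\chi}\,\rho_{\sigma,\chi}$ of $\C\cB$ is a linear combination of cuspidal irreducible Brauer characters if and only if
\begin{equation}\label{eqn:cuspidal}
\sum_{\chi\in\Irr(W_\sigma)}f_{\sigma,\chi}\;\ee\bigl(cr\,\omega(\chi)\bigr)\,\chi(w)=0
\end{equation}
for all $\sigma$, all $w\in W_\sigma$, and all $r\in\Z_{(\ell)}$ such that $\ee(r)$ is an eigenvalue of $w$ on $E_\sigma$.
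\end{enumerate}
\end{thm}

Thus the number of simple modules with any given vertex is obtained from ranks of explicit complex matrices.

\subsection{Overview of the proof of Theorem~\ref{thm:main}}

The kernel of Harish-Chandra restriction on the Grothendieck group is usually larger than the span of the cuspidal modules. We recover the lost information from the intertwining operators that act on $\sR_L^GX$. In Section~\ref{sec:spanning} we attach such an operator to every arc, and prove that the resulting traces separate the simple modules with vertex $L$. A power of each of these operators is a product of full twists. This lets us compute its eigenvalues on ordinary characters, which we do in Section~\ref{sec:completion}. A basic set theorem for cosets of Levi subgroups then finishes the proof.

\begin{rmk}
Several ingredients come from the theory of Iwahori--Hecke algebras. Geck--Rouquier~\cite{gr} count simple modules by the rank of a specialized character table. Our operators generalize the good elements of Geck--Michel~\cite{gm}, and Lemma~\ref{lem:flow} is a variant of the gradient flow argument of He--Nie~\cite{hn}. The computation of eigenvalues follows Springer's method, as used by Brou\'e--Michel~\cite{bm} for roots of the full twist.
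\end{rmk}

\subsection{Determination of the series of unipotent modules}

To locate individual modules, we need labels for them. The \emph{level} of a unipotent character $\rho$ is $a_\rho+A_\rho$, the sum of the valuation and the degree of its generic degree. For fixed $\sigma$, the level of $\rho_{\sigma,\chi}$ is $-\omega(\chi)$ plus a constant; see~\cite[\S9.4]{gp}.

Suppose that $p$ is also good. Brunat--Dudas--Taylor~\cite[Theorem~A]{bdt} proved that the unipotent decomposition matrix is block triangular for the order on families, with identity matrices on the diagonal. The level is strictly monotone for this order. Hence there is a unique bijection $\rho\mapsto S_\rho$ from the unipotent characters to the simple modules in unipotent blocks such that
\begin{equation}\label{eqn:triangular}
\bar\rho=S_\rho+(\text{modules $S_{\rho'}$ with $\rho'$ of lower level}).
\end{equation}
The same holds for every split Levi subgroup.

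\begin{thm}\label{thm:unipotent}
Assume in addition that $p$ is good, and let $\rho$ be a unipotent character.
\begin{enumerate}
\item The module $S_\rho$ is cuspidal if and only if the system~\eqref{eqn:cuspidal} has a solution of the form $\rho$ plus unipotent characters of lower level.
\item The vertex of $S_\rho$ is the smallest $L$ for which the space in Theorem~{\rm\ref{thm:main}(1)} contains a vector of the form $\rho$ plus unipotent characters of higher level. Its series is given by the rule of Theorem~{\rm\ref{thm:series}}.
\item If $S_\rho$ lies in the series of $(L,S_\psi)$, then the ordinary cuspidal supports of $\rho$ and $\psi$ are conjugate in $G$.
\end{enumerate}
\end{thm}

Part (3) says that the modular series refine the ordinary ones. For unitary groups this is the statement about $2$-cores conjectured in~\cite{ghj} and proved in~\cite{dvv1}.

\subsection{Classification of cuspidal modules and rational Cherednik algebras}

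Let $\cO_\sigma$ be category $\cO$ for the rational Cherednik algebra of $(W_\sigma,E_\sigma\otimes\C)$ with parameters $s\mapsto c\,c_s$~\cite{ggor}. Denote its standard and simple objects by $\Delta_\sigma(\chi)$ and $\sL_\sigma(\chi)$. Our normalization is that the Euler element acts on the lowest weight $\chi$ by $-c\,\omega(\chi)$ plus a constant. This category has its own Harish-Chandra series, recalled in \S\ref{ss:supports}. We call $\ell$ \emph{very good for $W$} if it is good for $W$ and does not divide $n$ for any component of $W$ of type $A_{n-1}$.

\begin{thm}\label{thm:cherednik}
Keep the hypotheses of Theorem~{\rm\ref{thm:main}}.
\begin{enumerate}
\item Suppose that $\ell$ is very good for $W$. Then $\rho_{\sigma,\chi}\mapsto[\Delta_\sigma(\chi)]$ maps the span of the cuspidal Brauer characters isomorphically onto the span of the finite-dimensional simple objects of the categories $\cO_\sigma$. If $p$ is good and $\sigma$ is unipotent, then
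\[
S_{\rho_{\sigma,\chi}}\text{ is cuspidal}\quad\Longleftrightarrow\quad\dim\sL_\sigma(\chi)<\infty .
\]
\item Suppose that $p$ is good and $\ell\nmid|W|$, and let $\sigma$ be unipotent. Then the bijections $S_{\rho_{\sigma,\chi}}\leftrightarrow\sL_\sigma(\chi)$, for $G$ and for its Levi subgroups containing $L_\sigma$, match the Harish-Chandra series on the two sides.
\end{enumerate}
\end{thm}

Part (1) is a counterpart for finite groups of~\cite[Theorem~1.5]{ahjr}: even if $\ell$ divides $|W|$, cuspidality is governed by a category in characteristic zero. A correspondence of this kind was known for general linear and unitary groups; see~\cite{dvv1}. For exceptional Coxeter groups, Losev--Shelley-Abrahamson~\cite{lsa}, following computations of Norton, counted the simple objects of category $\cO$ with each support. Theorem~\ref{thm:cherednik} transfers these counts to the finite exceptional groups, including $E_7(q)$ and $E_8(q)$.

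\begin{rmk}
We do not determine decomposition numbers, and we have no explicit answer when $\ell$ is bad. The hypothesis on $p$ is used only through~\eqref{eqn:triangular}.
\end{rmk}

\section{A spanning theorem}\label{sec:spanning}

In this section $\ell$ may be any prime other than $p$, and the centre of $\bG$ plays no role.

\subsection{Statement of the spanning theorem}\label{ss:operators}

Let $E$ be a flat and $L=L_E$. The reflecting hyperplanes not containing $E$ cut out a hyperplane arrangement in $E$. Its chambers $C$ correspond to the parabolic subgroups $L\ltimes U_C$. Let $e_C\in\Z[1/p]G$ be the averaging idempotent of $U_C$. It commutes with $L$, and $e_CX=\sR_L^GX$. If $n\in G$ represents $w\in W$, then $ne_Cn^{-1}=e_{wC}$. By~\cite{dd,hl3}, for any two chambers of $E$ and any $\Z[1/p]G$-module $X$,
\begin{equation}\label{eqn:invertible}
e_{C'}:e_CX\to e_{C'}X\quad\text{is bijective.}
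\end{equation}
Say that $C'$ lies \emph{between} $C$ and $C''$ if no hyperplane separates it from both. Then $U_{C'}=(U_{C'}\cap U_{C''})(U_{C'}\cap U_C)$, so
\begin{equation}\label{eqn:between}
e_{C''}e_{C'}e_C=e_{C''}e_C .
\end{equation}

An \emph{arc in $V$} is an arc for the trivial character of the torus $L_V$; thus $w\in W$ and $\lambda_i\in V\otimes\C$. We normalize arcs by requiring that $r_i\ge0$, and that a hyperplane contains $\re\lambda_i$ only if its complexification contains $\lambda_i$. This can be arranged without changing $\Theta_\gamma$, by rescaling the $\lambda_i$ and adding multiples of $d$ to the $r_i$.

Let $\gamma$ be an arc in $V$ with $L_\gamma=L_E$, and write $r=(r_1,\dots,r_k)$. If a root $\alpha$ does not vanish on $E$, let $i$ be the first index with $\alpha(\lambda_i)\neq0$. For $t\in\R^k$, consider the sign of $\re(\ee(t_i)\alpha(\lambda_i))$. Call $t$ \emph{regular} if none of these signs is zero. They then define a chamber $C(t)$ of $E$, namely the one containing $\sum_i\delta^i\re(\ee(t_i)\lambda_i)$ for small $\delta>0$. We have $C(t+r)=wC(t)$. Put $C_\gamma=C(0)$.

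A \emph{chain} from $t$ to $t'$ is a sequence of regular points $t=t^0,\dots,t^j=t'$ such that each difference $t^{a}-t^{a-1}$ lies in $[0,\frac12]^k$. Set
\[
\epsilon(t',t)=e_{C(t^j)}\cdots e_{C(t^0)} .
\]
This does not depend on the chain. Indeed, each sign depends on one coordinate and changes at most once during a step, so~\eqref{eqn:between} allows us to insert intermediate points. Two chains can thus be refined to monotone paths in a common grid, and such paths differ by moves across squares. Choose a representative $n$ of $w$, and define
\[
\beta_\gamma=n^{-1}\epsilon(r,0)\in e_{C_\gamma}\Z[1/p]G\,e_{C_\gamma}.
\]
This element acts invertibly on $e_{C_\gamma}X$, and $\beta_\gamma l=(n^{-1}ln)\beta_\gamma$ for $l\in L_\gamma$. Moreover $\beta_\gamma^j=n^{-j}\epsilon(jr,0)=\beta_{\gamma^j}$, where $\gamma^j$ is obtained from $\gamma$ by replacing $(w,r)$ with $(w^j,jr)$.

For $a\in\bk G$, the \emph{Brauer trace} $\tau(a,X)$ is the sum of the $[x]$, where $x$ runs over the eigenvalues of $a$ on $X$ with multiplicity. It is additive in $X$, and it reduces to $\tr(a,X)$.

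\begin{thm}\label{thm:spanning}
Let $L$ be a split Levi subgroup. Consider the functions $X\mapsto\tau(l\beta_\gamma,X)$ on the set of simple $\bk G$-modules, where $\gamma$ is an $\ell$-regular arc in $V$ with $L_\gamma\le L$, and $l\in L_\gamma$. They span the space of complex functions supported on the modules with $\sR_L^GX\neq0$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:spanning}}

We isolate the combinatorial step, because it will be used again in Section~\ref{sec:cherednik}. Let $E$ be a Euclidean space with a finite arrangement of linear hyperplanes, stable under a finite group $N$ of isometries. Let $\dist(C,C')$ be the number of hyperplanes separating two chambers. Arcs and the chambers $C_\gamma$ make sense for $(N,E)$. Call an arc \emph{short} if $0\le r_1<\dots<r_k\le\frac12$ and no hyperplane contains all the $\re\lambda_i$. The next lemma is proved in \S\ref{ss:flow}.

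\begin{lem}\label{lem:flow}
Suppose that a subspace $\cT(C,w)$ of a fixed vector space is given for each chamber $C$ and each $w\in N$. Assume that whenever $C'$ is adjacent to $C$ along a wall separating $C$ from $wC$, one of the following holds:
\begin{enumerate}
\item $\dist(C',wC')=\dist(C,wC)$ and $\cT(C',w)=\cT(C,w)$;
\item $\cT(C,w)$ lies in the sum of the $\cT(C'',w'')$ with $\dist(C'',w''C'')<\dist(C,wC)$.
\end{enumerate}
Then every $\cT(C,w)$ lies in the sum of the subspaces $\cT(C_\gamma,w')$ attached to the short arcs $\gamma=(w';\dots)$.
\end{lem}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:spanning}}]
The functions have the stated support because $\beta_\gamma=\beta_\gamma e_{C_\gamma}$. Write $L=L_E$, and let $\cS$ be the set of simple modules with vertex $L$. By induction on $L$, it suffices to show that the functions with $L_\gamma=L$ span $\C^{\cS}$ after restriction to $\cS$.

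Put $N=N_W(E)/W_E$. For $w\in N$ with representative $n$, let $\cT(C,w)\subset\bk^{\cS}$ be spanned by the functions
\[
X\mapsto\tr(ln^{-1}e_{wC}e_C,X),\qquad l\in L .
\]
If $x\in W$ and $xE\neq E$, then $U_{xC}\cap L$ is the unipotent radical of a proper parabolic subgroup of $L$. Hence $e_Ce_{xC}$ annihilates every $X\in\cS$. By the Bruhat decomposition, $e_C\bk Ge_C$ acts on these modules through the span of the elements $ln^{-1}e_{wC}e_C$. The $e_CX$ are pairwise non-isomorphic simple modules over this algebra, so their characters are linearly independent. Therefore the $\cT(C,w)$ add up to $\bk^{\cS}$.

Let $C,C'$ be adjacent. The same reasoning, applied in the Levi subgroup of their common wall, shows that on the modules in $\cS$ we have
\begin{equation}\label{eqn:quadratic}
e_Ce_{C'}e_C\in\bk L\,e_C+\bk L\,n_s^{-1}e_{C'}e_C .
\end{equation}
Here $s$ is the reflection in the wall and $n_s$ represents it; the second term is omitted if $s\notin N$.

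We now check the hypothesis of Lemma~\ref{lem:flow}. If the wall separates $C$ from $wC$, then by~\eqref{eqn:between} and the cyclic invariance of the trace,
\[
\tr(ln^{-1}e_{wC}e_C)=\tr(ln^{-1}e_{wC}e_{C'}\cdot e_{C'}e_C)=\tr(ln^{-1}e_{wC'}e_{wC}e_{C'}).
\]
If $wC$ lies between $C'$ and $wC'$, this gives (1). Otherwise $wC'$ lies between $C'$ and $wC$, so that
\[
e_{wC'}e_{wC}e_{C'}=(e_{wC'}e_{wC}e_{wC'})\,e_{C'} .
\]
Applying~\eqref{eqn:quadratic} to the pair $wC',wC$ gives $\cT(C,w)\subset\cT(C',w)+\cT(C',sw)$, where $swC'=wC$. The distances for these two terms are smaller by $2$ and by $1$, so (2) holds.

For a short arc we have $\beta_\gamma=n^{-1}e_{wC_\gamma}e_{C_\gamma}$. By Lemma~\ref{lem:flow}, the functions $\tr(l\beta_\gamma,-)$ with $L_\gamma=L$ therefore span $\bk^{\cS}$. Choose a power $j$ of $\ell$ such that $\gamma^j$ is $\ell$-regular and the values of this function lie in $\F_j$. Then
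\[
\tr(l\beta_\gamma,X)=\tr(l\beta_\gamma,X)^j=\tr\bigl((l\beta_\gamma)^j,X\bigr),\qquad (l\beta_\gamma)^j\in L\beta_{\gamma^j}.
\]
So the $\ell$-regular arcs already span $\bk^{\cS}$. A minor which is nonzero in $\bk$ lifts to a nonzero minor of Brauer traces, and the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flow}}\label{ss:flow}

We use induction on $\dist(C,wC)$. Let $\ee(\pm r_i)$, with $0\le r_1<\dots<r_k\le\frac12$, be the eigenvalues of $w$. A point $u\in C$ can be written as $\sum_i\re\lambda_i$, where $w\lambda_i=\ee(r_i)\lambda_i$. Consider the curve
\[
u(t)=\exp(tw)u=\sum_i e^{t\cos2\pi r_i}\,\re\bigl(e^{\sqrt{-1}\,t\sin2\pi r_i}\lambda_i\bigr).
\]
For $u$ outside a set of measure zero, the $\lambda_i$ define a normalized short arc $\gamma$, and the curve misses all intersections of two distinct hyperplanes. Fix such a $u$.

By simultaneous approximation, there are arbitrarily large $t$ for which all the numbers $e^{\sqrt{-1}\,t\sin2\pi r_i}$ are as close to $1$ as we wish. Since the $\cos2\pi r_i$ strictly decrease, $u(t)$ lies in $C_\gamma$ for some such $t$. Up to that time the curve, being analytic, meets the hyperplanes finitely often.

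Suppose that it arrives from a chamber $C_1$ at a point $u_0$ of a wall $H=\ker\alpha$, where $\alpha>0$ on $C_1$. The derivative of $\alpha(u(t))$ there is $\alpha(wu_0)$. If this vanished, we would have $u_0\in H\cap w^{-1}H$, and so $wH=H$. The whole curve would then lie in $H$, which is false. Hence $\alpha(wu_0)<0$. So the curve crosses $H$, and $H$ separates $C_1$ from $wC_1$.

The hypothesis thus applies at every crossing. If (1) always holds, then $\cT(C,w)=\cT(C_\gamma,w)$. Otherwise we apply the induction hypothesis at the first crossing where (1) fails.\qed

\section{Completion of the proof of Theorem~\ref{thm:main}}\label{sec:completion}

\subsection{Eigenvalues in Hecke algebras}\label{ss:hecke}

Let $\gamma$ be any arc for $\sigma$, and let $m$ be the least common denominator of the $r_i$. The $\lambda_i$ and $r_i$ determine $w$ up to multiplication by $W_k$. For each $w$-stable $\eta\in\Irr(W_k)$, choose an extension $\tilde\eta$ to $W_k\langle w\rangle$, and put
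\[
\Theta_{\gamma,\eta}=\sum_\chi\tr\bigl(w^{-1}\ee(c\,\Omega_\gamma),\Hom_{W_k}(\tilde\eta,\chi)\bigr)\,\rho_{\sigma,\chi}.
\]
This depends on $w$ only through the coset $wW_k$. The anti-automorphism $g\mapsto g^{-1}$ fixes $\Omega_\gamma$ and every character of $W_\sigma$, so $w$ may be replaced by $w^{-1}$ in the definition of $\Theta_\gamma$. Hence
\begin{equation}\label{eqn:components}
\Theta_\gamma=\sum_\eta\tilde\eta(w^{-1})\,\Theta_{\gamma,\eta}.
\end{equation}
The $\tilde\eta$ are linearly independent on the coset. So the $\Theta_\gamma$, with $w$ varying in its coset, have the same span as the $\Theta_{\gamma,\eta}$.

Choose a Weyl chamber of $W_k$, and take for $w$ the element of the coset preserving it. Then $w^m=1$. For regular $t$, the rule of \S\ref{ss:operators} selects a side of the mirror of each reflection in $W_\sigma\smallsetminus W_k$, and our chamber selects a side of the remaining mirrors. We get Weyl chambers $\fD(t)$ of $W_\sigma$ with $\fD(t+r)=w\fD(t)$. Take $\fD=\fD(0)$ as the fundamental chamber. The $W_i$ are then standard parabolic subgroups. Let $\cH_i\subset\cH=\cH_0$ be their Hecke algebras, with relations $(T_s-v^{2c_s})(T_s+1)=0$. Let $\pi_i\in\cH_i$ be the square of the basis element of the longest element.

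To a sequence of Weyl chambers $x_0\fD,\dots,x_j\fD$ with $x_0=1$ we attach the element
\begin{equation}\label{eqn:gallery}
T_{x_j^{-1}x_{j-1}}\cdots T_{x_1^{-1}x_0}\in\cH .
\end{equation}
It is unchanged if we delete a chamber lying between its neighbours. As in \S\ref{ss:operators}, the chains from $0$ to $r$ therefore define a single element $T_\gamma$. We have
\begin{equation}\label{eqn:braid}
T_\gamma T_s=T_{w^{-1}sw}T_\gamma\ \ (s\in W_k\text{ simple}),\qquad
T_\gamma\pi_i=\pi_iT_\gamma,\qquad
T_\gamma^m=\prod_{i=1}^k(\pi_{i-1}\pi_i^{-1})^{mr_i}.
\end{equation}
The first relation holds because the mirror of $s$ can be crossed either before or after following the chain. A chain from $0$ to the $i$th basis vector of $\R^k$ crosses the mirrors of $W_{i-1}\smallsetminus W_i$ once in its first half and once in its second half, so it gives $\pi_{i-1}\pi_i^{-1}$. The other two relations then follow from independence of the chain, since $\pi_0$ is central.

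We use the same letters for characters of Coxeter groups and the corresponding Hecke modules. By the first relation, $T_\gamma$ acts on the isotypic component $\eta\otimes\Hom_{\cH_k}(\eta,\chi)$ as the tensor product of an operator on $\eta$, independent of $\chi$, and an operator $T_{\gamma,\eta}$ on the second factor.

\begin{lem}\label{lem:eigenvalues}
Choose any $m$th root of $v$. Up to a nonzero factor independent of $\chi$, the eigenvalues of $T_{\gamma,\eta}$ are those of $w^{-1}v^{2\Omega_\gamma}$ on $\Hom_{W_k}(\tilde\eta,\chi)$.
\end{lem}

\begin{proof}
Move $v^{1/m}$ along a path in $\C^\times$ from the chosen root to $1$, avoiding the finitely many points where some $\cH_i$ is not semisimple. The simple modules vary continuously. They keep their labels, since generic character values lie in $\C[v^{\pm1}]$; see~\cite[Theorem~9.3.5]{gp}.

Let $z_i$ be the central element of $\cH_i$ acting on each simple module by the integer by which $\sum_sc_s(1+s)$, summed over the reflections of $W_i$, acts on the corresponding $W_i$-module. Then $\pi_i=v^{2z_i}$ by~\cite[Theorem~9.2.2]{gp}. Hence $T_\gamma$ commutes with the $z_i$ for generic $v$, and so along the whole path. Put $Z=\sum r_i(z_{i-1}-z_i)$ and $y=T_\gamma v^{-2Z}$. By~\eqref{eqn:braid}, we have $y^m=1$, and $y$ induces a fixed diagram automorphism of $\cH_k$.

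Implement this automorphism on $\eta$ by a continuously varying operator of order dividing $m$. The operator then induced by $y$ on $\Hom_{\cH_k}(\eta,\chi)$ has order dividing $m$, and commutes with $Z$. The dimensions of their joint eigenspaces are constant along the path. At $v^{1/m}=1$ we have $y=w^{-1}$, and $Z-\Omega_\gamma$ is a scalar independent of $\chi$.
\end{proof}

\subsection{The operators in characteristic zero}

Let $\gamma$ be an $\ell$-regular arc in $V$, and put $L=L_\gamma$ and $C=C_\gamma$. For each $n$-stable $\psi\in\cB(L)$, choose an extension $\tilde\psi$ to $L\langle n\rangle$. If $\rho\in\cB$, then $\beta_\gamma$ acts on the component $\psi\otimes\Hom_L(\psi,e_C\rho)$ as $\tilde\psi(n^{-1})\otimes\beta_\psi$. The operator $\beta_\psi$ depends on $n$ only through its coset modulo $L$. Its eigenvalues are $\ell$-adic units, by~\eqref{eqn:invertible}. Let $\theta_{\gamma,\psi}\in\C\cB$ be the vector whose coefficient of $\rho$ is $\sum[x]$, summed over these eigenvalues.

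Let $(\sigma,\eta)$ be the label of $\psi$ as a character of $L$. Since $\psi$ is $n$-stable, we may change $n$ within its coset so that it fixes $\sigma$. Then $\gamma$ becomes an arc for $\sigma$, the group $W_k$ is the relative Weyl group of $\sigma$ in $L$, and $\eta$ is $w$-stable.

\begin{prop}\label{prop:theta}
The vector $\theta_{\gamma,\psi}$ is a nonzero multiple of $\Theta_{\gamma,\eta}$.
\end{prop}

\begin{proof}
Only the characters $\rho=\rho_{\sigma,\chi}$ contribute. Choose a chamber $D$ of the flat $E_\sigma$ having $C$ as a face, and use the Weyl chamber of $W_k$ containing $D$ in \S\ref{ss:hecke}. By~\cite{hl1,hl2}, the space $\Hom_{L_\sigma}(\sigma,e_D\rho)$ is the $\cH$-module $\chi$. On it, $T_x$ acts as a scalar multiple of $e_Dn_xe_D$, combined with an isomorphism between $\sigma$ and its twist by the representative $n_x$. Moreover $\Hom_L(\psi,e_C\rho)=\Hom_{\cH_k}(\eta,\chi)$.

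Write $\sim$ for equality on $\sigma$-isotypic components, up to a nonzero scalar independent of $\rho$. Suppose that chambers $D_1,D_2$ of $E_\sigma$ are adjacent along a wall which is not a mirror of $W_\sigma$. Then $\sigma$ induces irreducibly to the Levi subgroup of that wall, so $e_{D_1}e_{D_2}e_{D_1}\sim e_{D_1}$. It follows that
\[
e_{D_3}e_{D_2}e_{D_1}\sim e_{D_3}e_{D_1}
\]
for any three chambers such that no mirror of $W_\sigma$ separates $D_2$ from both $D_1$ and $D_3$. To see this, move $D_2$ towards $D_3$ one wall at a time. Use the preceding relation if the wall separates $D_2$ from $D_1$, and~\eqref{eqn:between} if it does not.

Consequently, in a product $n^{-1}e_{wD}\cdots e_D$ of idempotents of chambers of $E_\sigma$, we may replace each chamber by the $W_\sigma$-translate of $D$ in the same Weyl chamber. So such a product acts, up to a scalar, as the element~\eqref{eqn:gallery} of its sequence of Weyl chambers. Now let $D(t)$ be the chamber with $U_{D(t)}=U_{C(t)}(U_D\cap L)$. Then
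\[
e_D\beta_\gamma e_D=n^{-1}e_{wD}\,e_{D(t^j)}\cdots e_{D(t^0)}
\]
for a chain from $0$ to $r$. Since $D(t)\subset\fD(t)$ and $wD\subset\fD(r)$, this acts as a multiple of $T_\gamma$. Comparing tensor factors gives $\beta_\psi=a\,T_{\gamma,\eta}$, with $a\neq0$ independent of $\chi$.

Because $m$ is prime to $\ell$, there is an $m$th root of $v$ with $[v^{1/m}]=\ee(c/2m)$, and the eigenvalues of $w$ have order prime to $\ell$. Apply Lemma~\ref{lem:eigenvalues} with this root. The resulting common factor is a unit, since all the eigenvalues being compared are units. Applying $[\,\cdot\,]$ and summing proves the claim.
\end{proof}

\subsection{Basic sets for a coset}

We need the following extension of the independence statement of Geck--Hiss~\cite{gh}.

\begin{lem}\label{lem:coset}
Let $L=\bL^F$ be a split Levi subgroup, and let $n\in N_G(\bL)$ have order prime to $\ell$ modulo $L$. Choose an extension $\tilde\psi$ of each $n$-stable $\psi\in\cB(L)$. Then the restrictions of the $\tilde\psi$ to the $\ell$-regular elements of $Ln$ are linearly independent.
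\end{lem}

\begin{proof}
The $\tilde\psi$ are orthogonal on $Ln$. So it suffices to show that a linear combination $f$ vanishing on the $\ell$-regular elements of $Ln$ vanishes on all of $Ln$. Write an element of $Ln$ as $zx=xz$, where $z\in L$ is an $\ell$-element and $x\in Ln$ is $\ell$-regular.

Since $\ell$ is good, $\bM=C_{\bL}^\circ(z)$ is a Levi subgroup of $\bL$, not necessarily split. Its centre is a torus containing $z$, on which $x$ acts with order prime to $\ell$. The norm map for this action shows that $z$ lies in the identity component of the fixed points of $x$. A generic cocharacter of that component therefore defines an $x$-stable parabolic subgroup $\bM\ltimes\bU$ of $\bL$. Let
\[
Y=\{y\bU\in\bL/\bU\mid y^{-1}F(y)\in\bU\cdot F(\bU)\}.
\]
A pair $(g,h)\in Ln\times\bM^Fx$ acts on $Y$ by $y\mapsto gyh^{-1}$. Let $\Lambda(g,h)$ be its Lefschetz number, and put
\[
f^\flat(h)=|L|^{-1}\sum_{g\in Ln}f(g)\,\Lambda(g,h).
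\]
For $f=\tilde\psi$, this is the alternating trace of $h$ on the spaces $(\tilde\psi\otimes H^i_c(Y))^L$. Deligne--Lusztig cohomology respects Lusztig series~\cite[\S11]{br}, so their constituents lie in $\cB(\bM^F)$. The central $\ell$-element $z$ acts trivially on such characters. Hence $f^\flat(zx)=f^\flat(x)$.

By~\cite[Theorem~3.2]{dl}, $\Lambda(g,h)$ can be computed on the fixed points of the $\ell$-part $(g_\ell,h_\ell)$. By~\cite[\S3.A]{bdr}, there are no fixed points unless $g_\ell$ is $L$-conjugate to $h_\ell$, and the fixed points of $(z,z)$ form the finite set $C_L(z)$. So only $\ell$-regular $g$ contribute to $f^\flat(x)$, which is therefore zero. On the other hand,
\[
f^\flat(zx)=|C_L(z)|^{-1}\sum_{g\in Ln,\ g_\ell=z}f(g)\cdot\bigl|\{y\in C_L(z)\mid g=yzxy^{-1}\}\bigr|=f(zx).
\]
Thus $f(zx)=0$.
\end{proof}

\subsection{End of the proof}

Identify a linear form $\varphi$ on the Grothendieck group of $\bk G$-modules with $\sum_{\rho\in\cB}\varphi(\bar\rho)\rho$. The multiplicity of a simple module $X$ then becomes $\Phi_X$.

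Let $\gamma$ be an $\ell$-regular arc in $V$, and let $l\in L_\gamma$. Since $n^m\in L_\gamma$, an orbit of $n$ on $\cB(L_\gamma)$ has length $j$ prime to $\ell$. If $j>1$, then $l\beta_\gamma$ permutes the corresponding isotypic components cyclically. Its spectrum on their sum is then stable under multiplication by the $j$th roots of unity, and contributes nothing to the Brauer trace. Hence
\begin{equation}\label{eqn:expansion}
\tau(l\beta_\gamma,-)=\sum_{\psi\text{ stable}}\tilde\psi\bigl((ln^{-1})_{\ell'}\bigr)\,\theta_{\gamma,\psi}.
\end{equation}
By Lemma~\ref{lem:coset}, these forms span the same space as the $\theta_{\gamma,\psi}$ when $l$ varies. By Proposition~\ref{prop:theta} and~\eqref{eqn:components}, this is the span of the $\Theta_{\gamma'}$, where $\gamma'$ runs over the arcs for cuspidal data that have the same $\lambda_i$ and $r_i$ as $\gamma$. Every arc for a cuspidal datum arises in this way, by lifting $w$ to $W$. So Theorem~\ref{thm:spanning} gives Theorem~\ref{thm:main}(1).

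The span of the cuspidal Brauer characters is the common kernel of the forms $\Phi_X$ with $X$ not cuspidal. By part (1), it is the common kernel of the $\Theta_\gamma$ for $\ell$-regular arcs with $k\ge1$. For such an arc we have $\Omega_\gamma\in r_1\Omega_0+\C W_1$, and $\Omega_0$ acts on $\chi$ by $\omega(\chi)$. Every element of $wW_1$ has the eigenvalue $\ee(r_1)$, so $\Theta_\gamma$ is a linear combination of the forms~\eqref{eqn:cuspidal}. Conversely, $\ee(-cr_1\Omega_1)$ is invertible in $\C W_1$, so each form~\eqref{eqn:cuspidal} is a combination of vectors $\Theta_\gamma$ with $k=1$. This proves part (2).\qed

\section{Determining Harish-Chandra series}

\subsection{Leading terms}

In this subsection $p$ is good, and all characters, cuspidal data and modules are unipotent. Theorem~\ref{thm:main} applies separately to this summand of $\C\cB$. For a subspace $A$, let $\lead(A)$ be the set of those $\rho$ for which $A$ contains $\rho$ plus a combination of characters of higher level. By~\eqref{eqn:triangular}, $\Phi_{S_\rho}$ is a vector of this form. Hence, for any set $I$ of characters,
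\begin{equation}\label{eqn:lead}
\lead\bigl(\operatorname{span}\{\Phi_{S_\rho}\mid\rho\in I\}\bigr)=I .
\end{equation}

We write $\Theta_{\gamma,\psi}$ for $\Theta_{\gamma,\eta}$ if $\psi$ is the character of $L_\gamma$ labelled $(\sigma,\eta)$. Fix $L$ and a character $\psi$ of $L$. Using $\ell$-regular arcs only, let $A^>$ be the span of
\begin{itemize}
\item the $\Theta_\gamma$ with $L_\gamma<L$, and
\item the $\Theta_{\gamma,\psi'}$ with $L_\gamma=L$ and $\psi'$ of higher level than $\psi$.
\end{itemize}
Let $A^\ge$ be spanned by $A^>$ and the $\Theta_{\gamma,\psi}$ with $L_\gamma=L$.

\begin{thm}\label{thm:series}
If $S_\psi$ is cuspidal, the series of $(L,S_\psi)$ consists of the $S_\rho$ with $\rho\in\lead(A^\ge)\smallsetminus\lead(A^>)$.
\end{thm}

\begin{proof}
Let $\gamma$ be an $\ell$-regular arc in $V$ with $L_\gamma=L$. The bijection $\psi'\mapsto S_{\psi'}$ is determined by the decomposition matrix, so it commutes with the action of $n$. For stable $S=S_{\psi'}$, let $\tilde S$ be the extension that occurs in the reduction of $\tilde\psi'$.

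Given a $\bk G$-module $X$, consider the composition factors of $e_{C_\gamma}X$ under the joint action of $L$ and $\beta_\gamma$. A factor lying over a stable $S$ is a copy of $S$ on which $\beta_\gamma$ acts as $x\tilde S(n^{-1})$, for some $x\in\bk^\times$. Let $\mu_{\gamma,S}(X)$ be the sum of the corresponding $[x]$. The other factors contribute nothing to Brauer traces, as before. So, denoting Brauer characters by the same letters as modules,
\[
\tau(l\beta_\gamma,-)=\sum_{S\text{ stable}}\tilde S\bigl((ln^{-1})_{\ell'}\bigr)\,\mu_{\gamma,S}.
\]
By~\eqref{eqn:triangular}, on the $\ell$-regular elements of the coset the $\tilde\psi'$ and the $\tilde S$ are related by a unitriangular matrix. Comparison with~\eqref{eqn:expansion} and Lemma~\ref{lem:coset} give
\begin{equation}\label{eqn:mu}
\mu_{\gamma,S_{\psi'}}=\theta_{\gamma,\psi'}+(\text{a combination of $\theta_{\gamma,\psi''}$ with $\psi''$ of higher level}).
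\end{equation}
So we may replace $\Theta_{\gamma,\psi'}$ by $\mu_{\gamma,S_{\psi'}}$ in the definitions of $A^>$ and $A^\ge$.

By Theorem~\ref{thm:main}, the $\Theta_\gamma$ with $L_\gamma<L$ span the same space as the $\Phi_X$ with vertex smaller than $L$. Work modulo this space. Then the $\mu_{\gamma,S}$, for all $\gamma$ and $S$, have the same span as the $\Phi_X$ with vertex $L$. For such an $X$, the Mackey formula shows that $S$ occurs in $\sR_L^GX$ only if $X$ lies in the series of $(L,S)$. Thus $\mu_{\gamma,S}$ involves only that series, and is zero if $S$ is not cuspidal. Conjugate modules $S$ give the same span, since we may conjugate $\gamma$ as well. It follows that, for fixed cuspidal $S$, the $\mu_{\gamma,S}$ have the same span as the $\Phi_X$ in the series of $(L,S)$.

Hence $A^>$ and $A^\ge$ are spanned by sets of characters $\Phi_X$, and the difference between the two sets is the series of $(L,S_\psi)$. Now apply~\eqref{eqn:lead}.
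\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:unipotent}}]
By~\eqref{eqn:triangular}, the Brauer character of $S_\rho$ is $\rho$ plus characters of lower level. So (1) follows from Theorem~\ref{thm:main}(2). Part (2) follows from Theorem~\ref{thm:main}(1) and~\eqref{eqn:lead}. For (3), note that $A^>$ and $A^\ge$ are the direct sums of their components in the ordinary Harish-Chandra series. They differ only in the component belonging to the cuspidal support of $\psi$.
\end{proof}

\subsection{Two examples}

Let $G=\mathrm{GL}_n(q)$ with $n\ge2$, and let $\sigma$ be trivial. The equations~\eqref{eqn:cuspidal} with $r=0$ say that $\sum f_{\sigma,\chi}\chi$ vanishes off the $n$-cycles. So it is a multiple of $\sum_j(-1)^j\Lambda^jV$. Since $\omega(\Lambda^jV)=\binom n2-nj$, the equations for this vector read $\det(1-\ee(-cnr)w)=0$. Taking $w=1$ and $r=1$ forces $d\mid n$. Then only the $n$-cycles impose a condition, namely that $\gcd(cn,n)=n/d$ have no prime factor other than $\ell$. We recover the result of~\cite{dj} that a cuspidal unipotent module exists exactly when $n=d\ell^j$, and is then unique.

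Now let $G$ be arbitrary and $q\equiv1\pmod\ell$. Choose $v\equiv1$, and $c$ divisible by $2|W|$. Then $\Theta_\gamma=\sum_\chi\chi(w)\rho_{\sigma,\chi}$, and the $\lambda_i$ in an $\ell$-regular arc can be any eigenvectors of $w$ fixed by its $\ell$-part $w_\ell$. So the simple modules with vertex $L$ are as numerous as the conjugacy classes of pairs $(\sigma,w)$ for which the fixed space of $w_\ell$ in $E_\sigma$ is conjugate to the flat of $L$. For $E_8$, $\ell=7$ and $\sigma$ trivial, we find $108$ for the torus and $4$ for type $A_6$. These are also the sizes of the corresponding series of perverse sheaves in~\cite[Appendix~A]{ahjr}.

\section{Rational Cherednik algebras}\label{sec:cherednik}

\subsection{Series in category $\cO$}\label{ss:supports}

Fix $\sigma$ and put $\fh=E_\sigma\otimes\C$. For a parabolic subgroup $W'\subset W_\sigma$, let $\fh'$ be the set of points with stabilizer $W'$, and let $\cO'$ be category $\cO$ for $(W',\fh/\fh^{W'})$. We use the following results.

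\begin{enumerate}
\item[(O1)] \cite{ggor} The composition factors of $\Delta_\sigma(\chi)$ are $\sL_\sigma(\chi)$, once, and objects $\sL_\sigma(\chi')$ with $\omega(\chi')>\omega(\chi)$. (Recall that $c<0$.)
\item[(O2)] \cite[\S3]{be} There is an exact functor $\Res$ from $\cO_\sigma$ to $N_{W_\sigma}(W')$-equivariant local systems on $\fh'$ with fibres in $\cO'$. It annihilates exactly the objects whose support misses $\fh'$. The object $\Res\Delta_\sigma(\chi)$ has a filtration with associated graded $\bigoplus_\eta\Delta(\eta)\otimes\Hom_{W'}(\eta,\chi)$, where the second factor carries the connection
\[
\mathrm{d}+c\sum_{s\notin W'}c_s(1-s)\,\mathrm{d}\alpha_s/\alpha_s .
\]
\item[(O3)] \cite{lsa} Let $M$ be simple, and let $W'$ be minimal with $\Res M\neq0$. Then the fibres of $\Res M$ are sums of conjugates of a finite-dimensional simple object $S$. The pair $(W',S)$ is unique up to conjugacy, and $M$ is said to lie in its \emph{series}. Let $N_S$ be the stabilizer of $S$ in $N_{W_\sigma}(W')/W'$. As $M$ runs over the series, the spaces $\Hom(S,\Res M)$ are pairwise non-isomorphic simple modules over a twisted group algebra of $\pi_1(\fh'/N_S)$. On all of them, the generator of monodromy around a hyperplane satisfies a fixed polynomial equation. Its degree is $2$ if the reflection in that hyperplane belongs to $N_S$, and $1$ otherwise.
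\end{enumerate}

The local systems in (O2) were used by Griffeth--Gusenbauer--Juteau--Lanini~\cite{ggjl} to obtain necessary conditions for finite-dimensionality. Lemma~\ref{lem:flow} yields a complete criterion. Put $\Psi_\chi=\sum_{\chi'}[\Delta_\sigma(\chi'):\sL_\sigma(\chi)]\,\rho_{\sigma,\chi'}$.

\begin{prop}\label{prop:supports}
In the following statements all arcs for $\sigma$ are allowed, $\ell$-regular or not.
\begin{enumerate}
\item The $\Psi_\chi$ with $\Res\sL_\sigma(\chi)\neq0$ have the same span as the $\Theta_\gamma$ for which $W_k$ is conjugate to a subgroup of $W'$.
\item The rule of Theorem~{\rm\ref{thm:series}}, with parabolic subgroups of $W_\sigma$ in place of Levi subgroups and $-\omega$ as the level, gives the series of $\cO_\sigma$.
\item The span of the classes of finite-dimensional simple objects is the solution space of the equations~\eqref{eqn:cuspidal} for $\sigma$, with $r$ ranging over $\Q$ instead of $\Z_{(\ell)}$.
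\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma$ be an arc with $W_k=W'$. After adding multiples of $d$, we may assume that $0\le r_1<\dots<r_k$. For small $\delta>0$, the path
\begin{equation}\label{eqn:path}
t\mapsto\sum_i\delta^{r_i}\ee(r_it)\lambda_i,\qquad0\le t\le1,
\end{equation}
lies in $\fh'$ and joins a point to its image under $w$. Parallel transport followed by $w^{-1}$ gives an isomorphism $\beta$ from the fibre of $\Res M$ to its twist by $w$. For each $w$-stable simple object $S$ of $\cO'$, fix an isomorphism with its twist. A composition factor of the fibre with $\beta$ that lies over $S$ is then described by a scalar. Let $\mu_{\gamma,S}(M)$ be the sum of these scalars. It is additive in $M$, and vanishes unless $S$ occurs in $\Res M$.

As $\delta\to0$, the transport along~\eqref{eqn:path} for the connection in (O2) tends to $\ee(c\,\Omega_\gamma)$ times a scalar independent of $\chi$. The trace of the monodromy does not depend on $\delta$. So on $\Hom_{W'}(\tilde\eta,\chi)$ it is the coefficient of $\rho_{\sigma,\chi}$ in $\Theta_{\gamma,\eta}$, up to that scalar. By (O1) for $W'$, the $\mu_{\gamma,S}$ and the $\Theta_{\gamma,\eta}$ are therefore related by an invertible triangular matrix, as in~\eqref{eqn:mu}.

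We claim that, for finite-dimensional $S$, the $\mu_{\gamma,S}$ span all functions on the series of $(W',S)$. Consider the arrangement cut out by the mirrors of $W_\sigma$ in the fixed space of $W'$ in $E_\sigma$. Recall that the fundamental groupoid of $\fh'$ is generated by the positive crossings between adjacent chambers, and that positive minimal galleries with the same ends are homotopic. For $w\in N_S$, let $T(C,w)$ be transport along such a gallery from $C$ to $wC$, followed by $w^{-1}$. Let $\cT(C,w)$ be the span of its trace, as a function on the series.

The equations in (O3) are the analogue of~\eqref{eqn:quadratic}, and the homotopies just recalled are the analogue of~\eqref{eqn:between}. They reduce any gallery to minimal ones. So the $T(C,w)$ span the image of the twisted group algebra, and the $\cT(C,w)$ add up to the space of all functions. The calculation following~\eqref{eqn:quadratic} uses only these two relations, and so verifies the hypothesis of Lemma~\ref{lem:flow}. For a short arc, the real part of each root changes sign at most once along~\eqref{eqn:path}, and it does so with increasing argument. Hence that path represents a positive minimal gallery from $C_\gamma$ to $wC_\gamma$. The claim now follows from Lemma~\ref{lem:flow}.

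Part (1) follows from the claim by induction on $W'$, and part (2) follows as in the proof of Theorem~\ref{thm:series}. If $\fh^{W_\sigma}=0$, the finite-dimensional objects are those annihilated by $\Res$ for all $W'\neq W_\sigma$. Then (3) follows from (1), as Theorem~\ref{thm:main}(2) did from Theorem~\ref{thm:main}(1). If $\fh^{W_\sigma}\neq0$, both spaces in (3) are zero.
\end{proof}

\subsection{The case where $\ell$ does not divide $|W|$}

We prove Theorem~\ref{thm:cherednik}(2). For unipotent $\sigma$, every hyperplane of $E_\sigma$ is a mirror of $W_\sigma$; see~\cite[\S8.2]{lusztig}. So the flats contained in $E_\sigma$ correspond to the parabolic subgroups of $W_\sigma$. Since $W_\sigma$ is transitive on the chambers of $E_\sigma$, any conjugation between two such flats by an element of $W$ is induced by $W_\sigma$.

If $\ell\nmid|W|$, every arc is $\ell$-regular. Hence the $\sigma$-components of the spaces in Theorem~\ref{thm:main}(1) and Theorem~\ref{thm:series} are the spaces in Proposition~\ref{prop:supports}(1) and~(2). The two notions of level differ by a constant, so the leading terms agree.\qed

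\subsection{The very good case}

\begin{lem}\label{lem:very-good}
Suppose that $\ell$ is very good for $W$. If $\xi$ is an eigenvalue of $w\in W_\sigma$ on $E_\sigma$, then so is $[\xi]$.
\end{lem}

\begin{proof}
The representation $V\otimes\C$ has a $\overline{\Z}_\ell$-lattice $M$ which is a direct summand of a permutation module. It suffices to see this for $W$ irreducible. In type $A_{n-1}$ use the natural module of rank $n$, and in the other classical types the permutation module on the vectors $\pm\varepsilon_i$. In exceptional types use the permutation module on the roots: one has $\sum_\alpha\langle x,\alpha^\vee\rangle\alpha=2hx$, where $h$ is the Coxeter number, and all prime factors of $2h$ are bad.

Let $\Gamma$ be the inverse image of $\langle w\rangle$ in $N_W(E_\sigma)$, and regard $\xi$ as a linear character of $\Gamma$. It occurs in $M$, so its reduction has an eigenvector in $M\otimes\bk$. In a permutation module, eigenvectors for a character of order prime to $\ell$ are combinations of twisted orbit sums, so they lift from $\bk$ to $\overline{\Z}_\ell$. The same is then true in a direct summand. Hence $[\xi]$ has an eigenvector in $M$. This vector is fixed by $W_{E_\sigma}$, so it lies in $E_\sigma\otimes\C$.
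\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:cherednik}(1)}]
By Theorem~\ref{thm:main}(2) and Proposition~\ref{prop:supports}(3), we must show that the equations~\eqref{eqn:cuspidal} with $r\in\Q$ follow from those with $r\in\Z_{(\ell)}$.

We first check that neither solution space changes when $c$ is replaced by $c-2$. Each is the common kernel of a family of $\Theta_{\gamma,\eta}$ with $k=1$. For such an arc, write $r=r_1$, and let $t_\chi$ be the trace of $w^{-1}$ on $\Hom_{W_1}(\tilde\eta,\chi)$. By Lemma~\ref{lem:eigenvalues}, the vector $(v^{2r\omega(\chi)}t_\chi)_\chi$ is, up to a scalar, independent of the choice of $v^{1/m}$. So $\ee(2r\omega(\chi))$ takes the same value for all $\chi$ with $t_\chi\neq0$. Therefore the change in $c$ only rescales $\Theta_{\gamma,\eta}$.

Let $\ell^a$ be the $\ell$-part of $|W|$. Since $c/2\in\Z_{(\ell)}$, we may now assume that $\ell^a$ divides the numerator of $c$. Suppose that $\ee(r)$ is an eigenvalue of $w\in W_\sigma$. As $d$ is prime to $\ell$, there is an $r'\in\Z_{(\ell)}$ with $r-r'\in d\ell^{-a}\Z$. Then $\ee(r')=[\ee(r)]$ is an eigenvalue of $w$ by Lemma~\ref{lem:very-good}, and $c(r-r')\in\Z$. So the equation for $(w,r)$ coincides with the equation for $(w,r')$.

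This proves the equality of the two spans. Suppose finally that $p$ is good and $\sigma$ is unipotent. By (O1), the class of $\sL_\sigma(\chi)$ is $[\Delta_\sigma(\chi)]$ plus terms of lower level. Hence $\sL_\sigma(\chi)$ is finite-dimensional exactly when~\eqref{eqn:cuspidal} has a solution of the form $\rho_{\sigma,\chi}$ plus terms of lower level. By Theorem~\ref{thm:unipotent}(1), this is the condition for $S_{\rho_{\sigma,\chi}}$ to be cuspidal.
\end{proof}

\begin{thebibliography}{GGOR}

\bibitem[AHJR]{ahjr}
P.~Achar, A.~Henderson, D.~Juteau and S.~Riche, \emph{Modular generalized Springer correspondence III: exceptional groups}, Math. Ann. \textbf{369} (2017), 247--300.

\bibitem[BE]{be}
R.~Bezrukavnikov and P.~Etingof, \emph{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math. \textbf{14} (2009), 397--425.

\bibitem[BDR]{bdr}
C.~Bonnaf\'e, J.-F.~Dat and R.~Rouquier, \emph{Derived categories and Deligne--Lusztig varieties II}, Ann. of Math. \textbf{185} (2017), 609--670.

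\bibitem[BR]{br}
C.~Bonnaf\'e and R.~Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. IH\'ES \textbf{97} (2003), 1--59.

\bibitem[BM]{bm}
M.~Brou\'e and J.~Michel, \emph{Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees}, Finite reductive groups (Luminy, 1994), Progr. Math. \textbf{141}, Birkh\"auser, 1997, 73--139.

\bibitem[BDT]{bdt}
O.~Brunat, O.~Dudas and J.~Taylor, \emph{Unitriangular shape of decomposition matrices of unipotent blocks}, Ann. of Math. \textbf{192} (2020), 583--663.

\bibitem[DL]{dl}
P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976), 103--161.

\bibitem[DD]{dd}
R.~Dipper and J.~Du, \emph{Harish-Chandra vertices}, J. Reine Angew. Math. \textbf{437} (1993), 101--130.

\bibitem[DJ]{dj}
R.~Dipper and G.~James, \emph{Identification of the irreducible modular representations of $\mathrm{GL}_n(q)$}, J. Algebra \textbf{104} (1986), 266--288.

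\bibitem[DM]{dm}
O.~Dudas and G.~Malle, \emph{Decomposition matrices for groups of Lie type in non-defining characteristic}, arXiv:2001.06395.

\bibitem[DVV1]{dvv1}
O.~Dudas, M.~Varagnolo and E.~Vasserot, \emph{Categorical actions on unipotent representations of finite unitary groups}, Publ. Math. IH\'ES \textbf{129} (2019), 129--197.

\bibitem[DVV2]{dvv2}
O.~Dudas, M.~Varagnolo and E.~Vasserot, \emph{Categorical actions on unipotent representations of finite classical groups}, Categorification and higher representation theory, Contemp. Math. \textbf{683}, Amer. Math. Soc., 2017, 41--104.

\bibitem[Et]{eteve}
A.~Eteve, \emph{Generic unipotent representations of finite reductive groups}, preprint arXiv:2611.16014.

\bibitem[GH]{gh}
M.~Geck and G.~Hiss, \emph{Basic sets of Brauer characters of finite groups of Lie type}, J. Reine Angew. Math. \textbf{418} (1991), 173--188.

\bibitem[GHM1]{ghm1}
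M.~Geck, G.~Hiss and G.~Malle, \emph{Cuspidal unipotent Brauer characters}, J. Algebra \textbf{168} (1994), 182--220.

\bibitem[GHM2]{ghm2}
M.~Geck, G.~Hiss and G.~Malle, \emph{Towards a classification of the irreducible representations in non-describing characteristic of a finite group of Lie type}, Math. Z. \textbf{221} (1996), 353--386.

\bibitem[GM]{gm}
M.~Geck and J.~Michel, \emph{`Good' elements of finite Coxeter groups and representations of Iwahori--Hecke algebras}, Proc. London Math. Soc. \textbf{74} (1997), 275--305.

\bibitem[GP]{gp}
M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

\bibitem[GR]{gr}
M.~Geck and R.~Rouquier, \emph{Centers and simple modules for Iwahori--Hecke algebras}, Finite reductive groups (Luminy, 1994), Progr. Math. \textbf{141}, Birkh\"auser, 1997, 251--272.

\bibitem[GGOR]{ggor}
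V.~Ginzburg, N.~Guay, E.~Opdam and R.~Rouquier, \emph{On the category $\mathcal{O}$ for rational Cherednik algebras}, Invent. Math. \textbf{154} (2003), 617--651.

\bibitem[GGJL]{ggjl}
S.~Griffeth, A.~Gusenbauer, D.~Juteau and M.~Lanini, \emph{Parabolic degeneration of rational Cherednik algebras}, Selecta Math. \textbf{23} (2017), 2705--2754.

\bibitem[GrH]{grh}
J.~Gruber and G.~Hiss, \emph{Decomposition numbers of finite classical groups for linear primes}, J. Reine Angew. Math. \textbf{485} (1997), 55--91.

\bibitem[GHJ]{ghj}
T.~Gerber, G.~Hiss and N.~Jacon, \emph{Harish-Chandra series in finite unitary groups and crystal graphs}, Int. Math. Res. Not. (2015), no.~22, 12206--12250.

\bibitem[HN]{hn}
X.~He and S.~Nie, \emph{Minimal length elements of finite Coxeter groups}, Duke Math. J. \textbf{161} (2012), 2945--2967.

\bibitem[Hi]{hiss}
G.~Hiss, \emph{Harish-Chandra series of Brauer characters in a finite group with a split $BN$-pair}, J. London Math. Soc. \textbf{48} (1993), 219--228.

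\bibitem[HL1]{hl1}
R.~B.~Howlett and G.~I.~Lehrer, \emph{Induced cuspidal representations and generalised Hecke rings}, Invent. Math. \textbf{58} (1980), 37--64.

\bibitem[HL2]{hl2}
R.~B.~Howlett and G.~I.~Lehrer, \emph{Representations of generic algebras and finite groups of Lie type}, Trans. Amer. Math. Soc. \textbf{280} (1983), 753--779.

\bibitem[HL3]{hl3}
R.~B.~Howlett and G.~I.~Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra \textbf{165} (1994), 172--183.

\bibitem[LSA]{lsa}
I.~Losev and S.~Shelley-Abrahamson, \emph{On refined filtration by supports for rational Cherednik categories $\mathcal{O}$}, Selecta Math. \textbf{24} (2018), 1729--1804.

\bibitem[Lu]{lusztig}
G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud. \textbf{107}, Princeton University Press, 1984.

\end{thebibliography}
\end{document}
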